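\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\J}{\mathcal{J}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ks}{k^{\mathrm{sep}}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Torsors under exceptional groups at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

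\begin{abstract}
Let $k$ be a field whose characteristic is different from $2,3,5$.
We prove that two groups of type $E_8$ over $k$ have the same mod $5$
Rost invariant if and only if they become isomorphic over an extension of
degree prime to $5$. Over a $5$-special field, the forms of $E_8$ are
therefore in bijective correspondence with the symbols in
$\HH^3(k,\Z/5)$. More generally, we determine all exceptional types and
odd primes $p$ for which the Rost invariant classifies torsors up to
extensions of degree prime to $p$. The only failures are $E_6$ and $E_8$
at $p=3$. We apply the results to rational orbits.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Throughout this paper, the characteristic of the field $k$ is different
from $2,3,5$ and $p$ is an odd prime. A field is {\it $p$-special} if the
degree of each of its finite extensions is a power of $p$. Any field has a
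$p$-special extension which is a union of finite extensions of degree
prime to $p$. By an {\it exceptional group} we mean an absolutely almost
simple, simply connected group of type $G_2,D_4,F_4,E_6,E_7$ or $E_8$.
It is not assumed to be split, or even isotropic. For such a group $G$ let
\begin{equation*}
r:\HH^1(k,G)\to \HH^3(k):=\HH^3(k,\Q/\Z(2))
\end{equation*}
be the Rost invariant (see \cite{GMS}) and $r_p$ its $p$-primary part.

Kato and Yukie \cite{KY} studied the action of $GE_6\times\GL(2)$ on
$V=\J\oplus\J$, where $\J$ is the exceptional Jordan algebra of an
octonion. They expressed the generic rational orbits by the Galois
cohomology of the stabilizer, whose semi-simple part has type $D_4$. For
the split octonion, they showed by explicit reductions that the orbit of
$x=(x_1,x_2)$ depends only on the cubic algebra defined by the binary form
$F_x=\det(v_1x_1+v_2x_2)$. If $\J$ is replaced by a division algebra,
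there are no unipotent elements with which to carry out such reductions.
The torsors to be trivialized still have Rost invariant $0$. So the orbit
problem is a case of the following basic question about exceptional groups.

\medskip
\noindent
{\it Is a torsor under an arbitrary exceptional group determined by its
Rost invariant?}
\medskip

\noindent
We consider this question one prime at a time. At the prime $2$ the answer
is negative, as the compact real form of $E_8$ shows. We settle it for all
odd primes. Our main theorem is the following.

\begin{thm}
\label{thm:main}
Let $G$ be an exceptional group over $k$ and $p$ an odd prime. If $p=3$,
assume that $G$ is not of type $E_6$ or $E_8$. Then a $G$-torsor $X$ has a
point over a finite extension of degree prime to $p$ if and only if
$r_p(X)=0$.
\end{thm}

The principal new case is $(E_8,5)$. A group $G$ of type $E_8$ corresponds
to a torsor under the split group, whose invariants we denote by
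$r(G),r_p(G)$. If $k$ contains a primitive fifth root of unity, we regard
$\HH^3(k,\Z/5)$ as a subgroup of $\HH^3(k)$ and call the elements
$(a)\cup(b)\cup(c)$, $a,b,c\in k^{\times}$, {\it symbols}.

\begin{thm}
\label{thm:E8}
\begin{itemize}
\item[(1)] Two groups $G,G'$ of type $E_8$ over $k$ become isomorphic over
a finite extension of degree prime to $5$ if and only if $r_5(G)=r_5(G')$.
\item[(2)] If $k$ is $5$-special, then $G\mapsto r(G)$ is a bijection from
the set of isomorphism classes of groups of type $E_8$ over $k$ to the set
of symbols in $\HH^3(k,\Z/5)$.
\end{itemize}
\end{thm}

In the two cases excluded from Theorem \ref{thm:main}, the Rost invariant
does not even determine the twisted group.

\begin{thm}
\label{thm:fail}
For each of the types $E_6,E_8$, there exist a field $K$ of characteristic
$0$, an exceptional group $G$ of that type over $K$ and a $G$-torsor $X$
with $r(X)=0$, such that $G$ and its twist by $X$ are not isomorphic over
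any finite extension of $K$ of degree prime to $3$.
\end{thm}

Theorem \ref{thm:main} has the following consequences for rational orbits.

\begin{thm}
\label{thm:orbits}
\begin{itemize}
\item[(1)] Let $k$ be $5$-special and $G$ a group of type $E_8$ over $k$.
Let $\mathcal O\subset G$ be the geometric conjugacy class of an element
of order $5$ whose centralizer has type $A_4\times A_4$. Then
$G(k)\backslash\mathcal O(k)$ is in bijective correspondence with the
isomorphism classes of central simple algebras $A$ of degree $5$ such that
$r(G)\in[A]\cup k^{\times}$.
\item[(2)] Let $k$ be $3$-special and $\J$ any exceptional Jordan algebra
over $k$, possibly a division algebra. Then two semi-stable points of
$\J\oplus\J$ lie in the same rational orbit of $GE_6\times\GL(2)$ if and
only if they define isomorphic cubic algebras.
\end{itemize}
\end{thm}

Three exceptional groups have forms attached to symbols of degree $3$
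through a self-centralizing subgroup $(\Z/p)^3$:

(a) $G_2$ with $p=2$,

(b) $F_4$ with $p=3$,

(c) $E_8$ with $p=5$

\noindent
(see \cite{Serre}, \cite{Gar09}). In (a), it is classical that the symbol
determines the octonion. In (b), Theorem \ref{thm:main} is due to Rost
\cite{Rost}, and the case $(E_7,3)$ is an easy consequence of it. The
preprint \cite{CLP} states the stronger result that no field extension is
needed for first Tits constructions. In (c), Chernousov \cite{Che} proved
Theorem \ref{thm:main} for the split group. This says when a form is
split, but does not compare two anisotropic forms, and we are not aware of
an earlier result which does. Our proof treats (b), (c) and the
trialitarian groups at the same time. Theorem \ref{thm:orbits}(2) is close
to the Skolem--Noether theorem of Garibaldi and Petersson \cite{GP}. We do
not know whether the extension in Theorem \ref{thm:E8}(1) can be avoided
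for the forms attached to symbols.

The idea of the proof is as follows. If $r(X)=0$, then $X$ carries a
motivic cohomology class $\rho$ of bidegree $(3,2)$. For $E_8$, the Milnor
operations turn $\rho$ into cycles $Q_1\rho,Q_2\rho$ of codimensions
$6,26$. Since $6\cdot24+26\cdot4=248$, the product
\begin{equation*}
(Q_1\rho)^{24}(Q_2\rho)^4
\end{equation*}
is a zero-cycle on $X$. We show by a fixed point formula that its degree
is prime to $5$. The model for this cycle is the work of Karpenko and
Merkurjev \cite{KM} on $\SL_1(A)$ for $A$ of degree $p$, where a cycle of
codimension $p+1$ is obtained from the same class $\rho$. The use of
Milnor operations to produce cycles is due to Voevodsky. Fixed points of
$\mu_p^n$ were used by Rost in his work on norm varieties, and the
localization method we use is the one in \cite{Hau}. Theorem
\ref{thm:fail} rests on two known phenomena: Merkurjev's examples on
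reduced norms \cite{Mer} and the failure of the Hasse principle for
multinorm equations \cite{BLP}. We prove the forms of them which we need.

Section \ref{sec:prelim} collects the facts we quote. In Section
\ref{sec:finite}, we describe the groups by twisting with $(\Z/p)^3$. In
Section \ref{sec:cycle}, we construct the zero-cycle and compute its
degree. Theorems \ref{thm:main}, \ref{thm:E8} and \ref{thm:orbits} are
proved in Section \ref{sec:orbits} and Theorem \ref{thm:fail} in Section
\ref{sec:fail}.

\section{Preliminaries}
\label{sec:prelim}

In this section, we review the Rost invariant, motivic cohomology and
compactifications, and prove two elementary lemmas. From now on $p$ is $3$
or $5$, unless otherwise stated.

For a smooth variety $Y$ we have
$\HH^2(Y,\Z(2))=\HH^0(Y,K_2)$ and $\HH^3(Y,\Z(2))=\HH^1(Y,K_2)$, where the
right hand sides are Zariski cohomology groups. Let $\mathcal G$ be an
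absolutely almost simple, simply connected group scheme over a smooth
connected variety. By \cite[Theorem 4.7]{BD}, the classes in
$\HH^1(\mathcal G,K_2)$ which vanish on the unit section form an infinite
cyclic group with a canonical generator $\rho_{\mathcal G}$. It commutes
with base change and it is multiplicative. In particular,
\begin{equation}
\label{eq:additive}
(gh)^*\rho_{\mathcal G}=g^*\rho_{\mathcal G}+h^*\rho_{\mathcal G}
\end{equation}
for sections $g,h$. Over a field, $\HH^1(G,K_2)=\Z\rho_G$. Pulling back by
a homomorphism multiplies the canonical generator by the Dynkin index.
This index is $1$ for a simple subgroup generated by long root subgroups,
and for the standard inclusions $F_4\subset E_6\subset E_7$.

We use the following properties of the Rost invariant.

\begin{itemize}
\item[(R1)] If $G'$ is the twist of $G$ by a cocycle $\xi$ with values in
$G$, then the twisting bijection $\HH^1(k,G')\to\HH^1(k,G)$ adds $r(\xi)$
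to the invariant (see \cite[Lemme 7]{Gille}).
\item[(R2)] A homomorphism of simply connected groups multiplies $r$ by
the Dynkin index. If the source is a product, the contributions of the
factors are added (see \cite[Part II, \S9]{GMS}).
\item[(R3)] We have $\HH^1(k,\SL_1(A))=k^{\times}/\Nrd(A^{\times})$ and
$r(\lambda)=\pm[A]\cup(\lambda)$, with a sign independent of $A$ (see
\cite{GQ}). Suppose that $A$ has prime degree. Then $r(\lambda)=0$ only if
$\lambda$ is a reduced norm, and the elements of $\HH^3(k)$ which vanish
over the function field of the Severi--Brauer variety of $A$ are those of
$[A]\cup k^{\times}$ (see \cite{MS}, \cite{Peyre}).
\item[(R4)] For a $G$-torsor $X$, the kernel $I$ of
$\HH^3(k)\to\HH^3(k(X))$ is generated by $r(X)$, and there is an exact
sequence
\begin{equation*}
\HH^1(X,K_2)\to\HH^1(X_{\ks},K_2)=\Z\to I
\end{equation*}
(see \cite[Part II, \S\S8--9]{GMS}).
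\item[(R5)] The kernel of $r$ is trivial for quasi-split groups of types
$D_4,F_4$ (see \cite{Gar01}), and for the split group of type $E_8$ over a
$5$-special field (see \cite{Che}, \cite[\S15]{Gar09}).
\end{itemize}

Let $\HH^{i,j}(Y)=\HH^i(Y,\Z/p(j))$ and let $\Ch^i(Y)=\HH^{2i,i}(Y)$ be
the Chow group modulo $p$. We denote the integral Bockstein map by
$\delta$ and its reduction by $\beta$. The Milnor operations $Q_n$ are
derivations of bidegree $(2p^n-1,p^n-1)$, which commute with pull-backs and
field extensions (see \cite{Voe}, \cite{HKO}). Composing with reduction
modulo $p$, we obtain homomorphisms
\begin{equation*}
Q_n:\HH^1(Y,K_2)\to\Ch^{p^n+1}(Y).
\end{equation*}
By \cite[\S\S6, 13]{Voe}, the cohomology of the classifying space of
$\mu_p^3$ is
\begin{equation}
\label{eq:BS}
\HH^{*,*}(k)[v_1,v_2,v_3]\otimes\Lambda(u_1,u_2,u_3).
\end{equation}
Here $u_i\in\HH^{1,1}$, $v_i\in\HH^{2,1}$ are the classes of the $i$-th
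character, and
\begin{equation*}
\beta u_i=v_i,\quad Q_nu_i=v_i^{p^n},\quad \beta v_i=Q_nv_i=0.
\end{equation*}
Both $\beta$ and $Q_n$ vanish on $\HH^{1,1}(k)$ for reasons of degree.

For a semi-simple group $G$, let $\ol G$ be the normalization in $G$ of the
wonderful compactification of $G^{\ad}$ (see \cite[\S6.1]{BK}). It is a
projective variety containing $G$ as an open subset. Translations and
automorphisms of $G$ extend to it. Each boundary orbit maps to a product
of two flag varieties, of which we use the second. So a point $x$ of
$\partial G=\ol G\setminus G$ over a field $E$ determines a proper
parabolic subgroup $P_x\subset G_E$. The assignment $x\mapsto P_x$ is
invariant under left translations and commutes with automorphisms of $G$.

\begin{lem}
\label{lem:parabolic}
Let $S$ be a finite group of $k$-automorphisms of $G$ whose order is
invertible in $k$. If $S$ preserves a proper parabolic $k$-subgroup $P$,
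then the fixed subgroup $G^S$ contains a non-trivial split torus.
\end{lem}
\begin{proof}
Let $R$ be the unipotent radical of $P$. The group $R(k)$ acts simply
transitively on the Levi $k$-subgroups of $P$. It has an $S$-stable
filtration whose quotients are $k$-vector spaces, so $\HH^1(S,R(k))$ is
trivial and $S$ preserves a Levi subgroup. The sum of the coroots of the
roots in $R$ is a non-zero central cocharacter of this Levi subgroup. It
is defined over $k$ and fixed by $S$.
\end{proof}

The following identity is due to Glynn \cite{Glynn}. We include a proof.

\begin{lem}
\label{lem:sum}
Let $l_1,\ldots,l_n$ be linearly independent linear forms in
$x_1,\ldots,x_n$ over a field $E$ of characteristic $p$. Then
\begin{equation*}
\sum_{g\in\F_p^n}(l_1(g)\cdots l_n(g))^{p-1}
=(-1)^n\det(l_1,\ldots,l_n)^{p-1}\neq0.
\end{equation*}
\end{lem}
\begin{proof}
The sum of a monomial over $\F_p^n$ is $0$ unless each exponent is a
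positive multiple of $p-1$. So the left hand side is $(-1)^n$ times the
coefficient of $(x_1\cdots x_n)^{p-1}$ in $(l_1\cdots l_n)^{p-1}$. This
monomial spans the part of degree $n(p-1)$ of
$E[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p)$. The group $\GL(n)$ acts on this
line by a character, and diagonal matrices show that the character is
$\det^{p-1}$.
\end{proof}

\section{Finite subgroups}
\label{sec:finite}

In this section and the next, $k$ contains a primitive $p$-th root of
unity $\zeta$. We consider split groups $G_0\subset M$ in the following
three cases.
\begin{equation*}
\begin{array}{c|c|c|c}
G_0&M&p&d=\dim G_0\\ \hline
\Spin(8)&F_4&3&28\\
F_4&F_4&3&52\\
E_8&E_8&5&248
\end{array}
\end{equation*}

The group $M$ has a subgroup of maximal rank
\begin{equation*}
H=(\SL(p)\times\SL(p))/\langle(\zeta,\zeta^m)\rangle
\end{equation*}
for some $m$ prime to $p$. It is the centralizer of $z=(\zeta,1)$, which
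generates its center. For $F_4$ we let the first factor correspond to long
roots. Let $T\subset H$ be the diagonal torus. In the first case, $G_0$ is
generated by the long root subgroups with respect to $T$.

Let $\sigma=\mathrm{diag}(1,\zeta,\ldots,\zeta^{p-1})$ and let $\tau$ be
the cyclic permutation matrix such that $\sigma\tau=\zeta\tau\sigma$. The
elements
\begin{equation*}
g_1=(\tau,\tau),\quad g_2=(\sigma,\sigma^m),\quad g_3=z
\end{equation*}
of $H$ commute. We identify the group $S$ which they generate with
$\F_p^3$ and with $\mu_p^3$. It acts on $G_0$ by conjugation. If
$G_0=\Spin(8)$, then $g_2,g_3\in T\subset G_0$ and $g_1$ induces an outer
automorphism of order $3$. Let $S_0=S\cap G_0$. So
$S_0=\langle g_2,g_3\rangle$ in this case and $S_0=S$ in the others.

\begin{lem}
\label{lem:fixed}
The fixed point scheme of $S$ on $\ol{G_0}$ is the finite set $S_0$.
\end{lem}
\begin{proof}
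We may assume that $k=\ol k$. An element of $M$ which centralizes $S$ is
of the form $(h_1,h_2)\in H$. The subgroup $\langle\sigma,\tau\rangle$ of
$\PGL(p)$ is its own centralizer. So after multiplying by an element of
$S$, we may assume that $h_1$ is a scalar. The commutators with $g_1,g_2$
then have first component $1$. Hence $h_2$ commutes with $\tau,\sigma^m$
and is a scalar also. Therefore $M^S=S$ and $G_0^S=S_0$. This scheme is
smooth since $p$ is invertible in $k$. By Lemma \ref{lem:parabolic}, there
is no fixed point on $\partial G_0$.
\end{proof}

For $\xi=(a,b,c)\in\HH^1(k,S)=(k^{\times}/k^{\times p})^3$, let
$G_{\xi}\subset M_{\xi}$ be the twists of $G_0\subset M$. For a class in
$\HH^1(k,S)$ or $\HH^1(k,H)$, we use $r$ for the Rost invariant of its
image in $\HH^1(k,M)$.

\begin{lem}
\label{lem:boundary}
If $r_p(\xi)\neq0$, then every closed point of $\partial G_{\xi}$ has
degree divisible by $p$. So the degree of zero-cycles induces a
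homomorphism $\deg:\Ch^d(G_{\xi})\to\F_p$.
\end{lem}
\begin{proof}
Let $E$ be the residue field of such a point. Then $G_{\xi}$, and so
$M_{\xi}$, is isotropic over $E$. Hence the image of $\xi$ in $\HH^1(E,M)$
comes from a proper split Levi subgroup and, by Hilbert's Theorem 90, from
its derived group. The simple factors of this group are split and simply
connected. They have type $A,B,C$ if $M=F_4$, and type $A,D,E_6,E_7$ if
$M=E_8$. Their Rost invariants are killed by $2$ and by $12$ respectively
(see \cite[Part II]{GMS}). So $r_p(\xi)_E=0$, and $p$ divides $[E:k]$.
The second statement follows from the localization sequence for
$G_{\xi}\subset\ol{G_{\xi}}$.
\end{proof}

A class $\eta\in\HH^1(k,H)$ determines two central simple algebras $A,A'$
of degree $p$. Their Brauer classes are images of the single obstruction
to lifting $\eta$ to $\SL(p)\times\SL(p)$, and so $[A']=m[A]$. We call $A$
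the algebra of $\eta$.

\begin{prop}
\label{prop:forms}
Suppose that $k$ is $p$-special.
\begin{itemize}
\item[(1)] Every $k$-form of $G_0$ is isomorphic to some $G_{\xi}$.
\item[(2)] If $r(\xi)=0$, then $G_{\xi}$ is quasi-split.
\item[(3)] The map $\eta\mapsto(A,r(\eta))$ is a bijection from
$\HH^1(k,H)$ to the set of pairs $(A,\alpha)$, where $A$ is a central
simple algebra of degree $p$ up to isomorphism and
$\alpha\in[A]\cup k^{\times}$.
\end{itemize}
\end{prop}
\begin{proof}
(1) This is known for $F_4,E_8$ (see \cite{Gar09}), and the following
argument covers all three cases. Let $N$ be the normalizer of $G_0$ in
$M$. If $G_0=M$, then $N=\Aut(G_0)$. Otherwise
$N=\Spin(8)\rtimes\mathfrak S_3$ maps onto $\Aut(G_0)$ with kernel of
order $4$, and the forms of this kernel have no cohomology in positive
degrees over $k$. So every form of $G_0$ comes from $\HH^1(k,N)$.

Since the form has a maximal torus, the cocycle can be taken in the
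normalizer of $T$. Its image in the Weyl group of $M$ is a $p$-group. The
Sylow $p$-subgroups of this Weyl group have order $p^2$. So we may assume
that the image is contained in $\langle(\tau,1),(1,\tau)\rangle$. Then the
cocycle has values in the inverse image $H'\subset H\cap N$ of
\begin{equation*}
\PGL(p)\times(D\rtimes\langle\tau\rangle)\subset H/\langle z\rangle,
\end{equation*}
where $D$ is the diagonal torus of $\PGL(p)$.

Let $L=k[x]/(x^p-a)$ be the cyclic algebra given by the component in
$\langle\tau\rangle$. The corresponding twist of $D$ is
$\mathrm{Res}_{L/k}\Gm/\Gm$. Its first cohomology group is
$\mathrm{Br}(L/k)$, and $\HH^1(k,\langle\sigma\rangle)$ maps onto it. So
for some $b$, our class and $(a,b,1)$ have the same image in
$\HH^1(k,D\rtimes\langle\tau\rangle)$. Since $A'$ determines $A$, they
have the same image in $\HH^1(k,H'/\langle z\rangle)$. Therefore they
differ by an element $c$ of $\HH^1(k,\langle z\rangle)$, and our class is
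the image of $(a,b,c)$.

(2) If $G_0=M$, this is (R5). Let $G_0=\Spin(8)$ and $\xi_0=(a,1,1)$.
Since $\HH^1(k,\SL(3))$ is trivial, $r(\xi_0)=0$ and $\xi_0$ is
cohomologous in $H'$ to a cocycle with values in $\langle(1,\tau)\rangle$.
So $G_{\xi_0}$ contains the split group $\SL(3)$. It is either split or
trialitarian of rank $2$, and so is quasi-split. The group $G_{\xi}$ is
its twist by the image of $(b,c)\in\HH^1(k,S_0)$ in $\HH^1(k,G_{\xi_0})$.
By (R1), (R2) this image has invariant $r(\xi)=0$, and by (R5) it is
trivial.

(3) Every $A$ is cyclic and so is the algebra of some $(a,b,1)$. Over a
splitting field of $A$, the class $\eta$ lifts to $\SL(p)\times\SL(p)$ and
is trivial. Hence $r(\eta)\in[A]\cup k^{\times}$ by (R3). The classes with
a given algebra $A$ form one orbit under
$\HH^1(k,\langle z\rangle)=k^{\times}/k^{\times p}$. The element $z$ lies
in the subgroup $\SL_1(A)$ of the twist of $H$. So by (R1)--(R3), the
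action of $c$ adds $\pm[A]\cup(c)$ to $r(\eta)$, and it fixes $\eta$ if
this cup product is $0$.
\end{proof}

\section{Equivariant cycle}
\label{sec:cycle}

Let $e=p-1$ if $G_0=\Spin(8)$ and $e=p^2-1$ otherwise. In all three cases
\begin{equation*}
d=e(p+1)+(p-1)(p^2+1).
\end{equation*}
For a smooth variety $Y$ and $\rho\in\HH^1(Y,K_2)$, we define
\begin{equation*}
\Delta(\rho)=(Q_1\rho)^e(Q_2\rho)^{p-1}\in\Ch^d(Y).
\end{equation*}
The purpose of this section is to prove the following theorem.

\begin{thm}
\label{thm:degree}
If $r_p(\xi)\neq0$ and $G=G_{\xi}$, then $\deg\Delta(\rho_G)\neq0$ in
$\F_p$.
\end{thm}

We compute the degree on the split group, equivariantly for $S$. Let
$U=(\mathbb A^n\setminus\{0\})^3$ with $n>d$, on which $S=\mu_p^3$ acts by
scalars, and let $B=U/S$. In the degrees which we use, the cohomology of
$B$ is given by \eqref{eq:BS}. Let $\mathcal M=(M\times U)/S$, which is a
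group scheme over $B$, and let $\rho=\rho_{\mathcal M}$. Each $g\in S$ is
fixed by conjugation and so defines a section of $\mathcal M$. We put
$v=(v_1,v_2,v_3)$ and $v^q=(v_1^q,v_2^q,v_3^q)$.

\begin{prop}
\label{prop:values}
There exists $c_0\in\F_p^{\times}$ such that
\begin{equation*}
Q_i(g^*\rho)=c_0\det(g,v^{p^i},v)
\end{equation*}
for all $g\in S=\F_p^3$ and $i=1,2$.
\end{prop}
\begin{proof}
The proof has two steps.

(I) The formula holds for some $c_0\in\F_p$.

(II) The constant $c_0$ is not $0$.

\smallskip
(I) By \eqref{eq:BS}, the reduction of $g^*\rho$ in $\HH^{3,2}(B)$ has the
form
\begin{equation}
\label{eq:expansion}
\sum_{i,j}c_{ij}(g)u_iv_j+\sum_ja_j(g)v_j,\qquad
c_{ij}(g)\in\F_p,\ a_j(g)\in\HH^{1,1}(k).
\end{equation}
By \eqref{eq:additive}, the form $c(g,h,h')=\sum c_{ij}(g)h_ih'_j$ on $S$
is trilinear. It does not change under field extensions, so we compute it
over $\ol k$. The class \eqref{eq:expansion} is the reduction of an
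integral class and so is killed by $\beta$. Hence $\sum c_{ij}(g)v_iv_j=0$,
which means that $c$ is alternating in $h,h'$.

Let $g,h\in S$. Since $M$ is simply connected, the centralizer of $g$ is
connected and $g,h$ lie in a maximal torus $T'$. The element $g$ is fixed
by $T'$. So the restriction of $g^*\rho$ to the classifying space of
$\langle g,h\rangle$ comes from that of $T'$. The latter is approximated
by products of projective spaces and has $\HH^{3,2}=0$ over $\ol k$. It
follows that $c(g,g,h)=0$. Therefore $c$ is alternating and
$c=c_0\det$ for some $c_0$. Applying $Q_i$ to \eqref{eq:expansion}, we
obtain the formula.

\smallskip
(II) We may assume that $k=\ol k$. Suppose that $c_0=0$. Let
$\theta\in\HH^{0,1}(k)$ be the class such that $\delta\theta=\{\zeta\}$.
The group $\HH^{2,2}(B)$ has the basis $u_iu_j$ ($i<j$), $\theta v_i$. We
have $\delta(\theta v_i)=\{\zeta\}v_i=0$, because $\zeta$ is a $p$-th power
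and the integral class $v_i$ is killed by $p$. On the span of the
$u_iu_j$, the map $\beta$ is injective. So
\begin{equation}
\label{eq:kernel}
\Ker\,\delta=\Ker\,\beta=\langle\theta v_1,\theta v_2,\theta v_3\rangle
\quad\text{on }\HH^{2,2}(B).
\end{equation}
By \eqref{eq:additive}, $z^*\rho$ is killed by $p$ and so lies in the
image of $\delta$. Its reduction \eqref{eq:expansion} is $0$ by
assumption. Hence $z^*\rho=0$ in $\HH^1(B,K_2)$ by \eqref{eq:kernel}.

The first factor $\SL(p)$ of $H$ gives a subgroup
$\SL_1(\mathcal A)\subset\mathcal M$ of Dynkin index $1$, which contains
the section $z$. Here $\mathcal A$ is an Azumaya algebra on $B$. Its
generic fiber is the symbol algebra in two independent variables and is
not split. Let $\pi:Y\to B$ be the scheme of idempotents of rank one in
$\mathcal A$. It is an affine bundle over the Severi--Brauer scheme. We
define
\begin{equation*}
f:\Gm\times Y\ni(t,\varepsilon)\mapsto
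t(1-\varepsilon)+t^{1-p}\varepsilon\in\SL_1(\mathcal A).
\end{equation*}
We have $\HH^1(\Gm\times Y,K_2)=\HH^1(Y,K_2)\oplus\{t\}\,\Pic(Y)$ and
$f(1,\varepsilon)=1$. So $f^*\rho=\{t\}y$ for some $y\in\Pic(Y)$.

We determine $y$ on a geometric fiber of $\pi$. The Picard group of the
fiber is $\Z$, generated by the line bundle
$\mathcal L=\mathrm{Im}(\varepsilon)$. Up to sign, $\rho_{\SL(p)}$ is the
image of the tautological element of $K_1(\SL(p))$ under the edge map of
the Brown--Gersten--Quillen spectral sequence (see \cite{Sus91}). The
pull-back of this element by $f$ is
\begin{equation*}
\{t\}(p-[\mathcal L])+(1-p)\{t\}[\mathcal L]=p\{t\}(1-[\mathcal L]).
\end{equation*}
Therefore $y$ restricts to $\pm p\,c_1(\mathcal L)$.

Since $f(\zeta,\varepsilon)=z$, we have
\begin{equation*}
\delta(\theta y)=\{\zeta\}y=\pi^*z^*\rho=0.
\end{equation*}
So $\theta y$ is the reduction of an element of $\HH^0(Y,K_2)$. For a
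Severi--Brauer variety over a field $E$, the group $\HH^0(\,\cdot\,,K_2)$
is $K_2(E)$ (see \cite[Corollary 5.6]{Sus87}). As $\pi$ is smooth and
surjective, it follows that $\HH^0(Y,K_2)=\pi^*\HH^0(B,K_2)$. By
\eqref{eq:kernel}, $\theta y=\theta\pi^*y_0$ for some $y_0\in\Pic(B)$.
Multiplication by $\theta$ is injective on $\Pic(Y)/p$, as one sees from
the Kummer sequence in \'etale cohomology. Hence $y=\pi^*y_0+py_1$ with
$y_1\in\Pic(Y)$. Then $y_1$ generates the Picard group of the geometric
fibers, and so the generic fiber of $\mathcal A$ is split. This is a
contradiction.
\end{proof}

Let $\Ch^S_*$ denote equivariant Chow groups modulo $p$ (see \cite{EG}).
They are modules over the integral domain $R=\F_p[v_1,v_2,v_3]$. We denote
the push-forward $\Ch^S_*(\ol{G_0})\to R$ by $\int$. The next lemma is a
case of the usual localization formula.

\begin{lem}
\label{lem:localization}
Let $\omega\in R$ be the top Chern class of the representation
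$\mathrm{Lie}(G_0)$ of $S$. Then for all $x\in\Ch^S_*(\ol{G_0})$,
\begin{equation*}
\omega\int x=\sum_{g\in S_0}g^*(x|_{G_0}).
\end{equation*}
\end{lem}
\begin{proof}
Let $W=\ol{G_0}\setminus S_0$ and let $Z\subset W$ be a non-empty reduced
invariant closed subset. It has a non-empty invariant affine open subset,
on which $S$ acts non-trivially by Lemma \ref{lem:fixed}. So there is a
non-zero eigenfunction for a non-trivial character $\chi$. The non-zero
element $c_1(\chi)\in R$ annihilates the equivariant Chow group of the open
set where this function does not vanish. By Noetherian induction and the
localization sequence, some non-zero $s\in R$ annihilates $\Ch^S_*(W)$.

Hence $sx=\sum_{g\in S_0}g_*(f_g)$ with $f_g\in R$. The tangent space at
each $g$ is isomorphic to $\mathrm{Lie}(G_0)$ as a representation of $S$.
So $s\,g^*(x|_{G_0})=\omega f_g$, while $s\int x=\sum f_g$. Cancelling
$s$, we obtain the formula.
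\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
The restriction of $\Delta(\rho)$ to $(G_0\times U)/S$ is an element of
$\Ch^S_0(G_0)$. We extend it to $x\in\Ch^S_0(\ol{G_0})$. Then
$\int x\in\F_p$. Consider the linear forms
\begin{equation*}
l_1(g)=\det(g,v^p,v),\quad l_2(g)=\det(g,v^{p^2},v),\quad
l_3(g)=\det(g,v^{p^2},v^p)
\end{equation*}
over the quotient field $E$ of $R$. By Proposition \ref{prop:values} and
Lemma \ref{lem:localization},
\begin{equation}
\label{eq:total}
\omega\int x=\sum_{g\in S_0}l_1(g)^el_2(g)^{p-1}.
\end{equation}
The vectors $v,v^p,v^{p^2}$ form a basis of $E^3$, and so $l_1,l_2,l_3$
are linearly independent.

Suppose that $G_0=M$. For $g\in\F_p^3$ we have $l_1(g)^p=l_3(g)$. So the
summand in \eqref{eq:total} is $(l_1(g)l_2(g)l_3(g))^{p-1}$, and the sum is
not $0$ by Lemma \ref{lem:sum}. Suppose that $G_0=\Spin(8)$. The common
kernel of $l_1,l_2$ is the line $Ev$. It is not contained in the plane
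spanned by $S_0$, because $v_1\neq0$. So $l_1,l_2$ are independent on this
plane, and the sum is again not $0$ by Lemma \ref{lem:sum}. Therefore
$\int x\neq0$ in all cases.

There is a $k$-point of $B$ over which the fiber of $(\ol{G_0}\times U)/S$
is $\ol{G_{\xi}}$. Restriction to a fiber commutes with proper
push-forward. So $x$ restricts to a zero-cycle on $\ol{G_{\xi}}$ of degree
$\int x$ modulo $p$. Since $G_0\subset M$ has Dynkin index $1$, the further
restriction to $G_{\xi}$ is $\Delta(\rho_G)$. By Lemma
\ref{lem:boundary}, $\deg\Delta(\rho_G)=\int x\neq0$.
\end{proof}

\section{Rational points and rational orbits}
\label{sec:orbits}

In this section, we carry the zero-cycle of Section \ref{sec:cycle} over
from the group to its torsors.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition $r_p(X)=0$ is necessary by restriction and corestriction.
We prove that it is sufficient.

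By a theorem of Tits (see \cite[\S2]{Serre}), every $G$-torsor has a point
over an extension whose degree is divisible only by the primes $2$ for
$G_2$, $2,3$ for $D_4,F_4,E_6,E_7$ and $2,3,5$ for $E_8$. So only the
cases
\begin{equation*}
(D_4,3),\quad(F_4,3),\quad(E_8,5),\quad(E_7,3)
\end{equation*}
remain. We may assume that $k$ is $p$-special. Then $\zeta\in k$,
$r(X)=0$, and we have to show that $X(k)\neq\emptyset$.

We consider the first three cases. By Proposition \ref{prop:forms}(1),
$G=G_{\xi}$ for some $\xi$. If $r(\xi)=0$, then $G$ is quasi-split by
Proposition \ref{prop:forms}(2), and $X$ is trivial by (R5).

Suppose that $r(\xi)\neq0$. Note that $r(\xi)=r_p(\xi)$ since $k$ is
$p$-special. By (R4), there is a class $\rho_X\in\HH^1(X,K_2)$ which
generates $\HH^1(X_{\ks},K_2)$. Let $y$ be a zero-cycle on $X$ which
represents $\Delta(\rho_X)$. Let $K=k(X)$. By (R4) again,
$r_p(\xi)_K\neq0$. The generic point of $X$ gives an isomorphism
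$X_K\cong G_K$, under which $\rho_X$ corresponds to $\pm\rho_{G_K}$. So
$y_K$ represents $\Delta(\rho_{G_K})$. By Theorem \ref{thm:degree} over
$K$, the integer $\deg y=\deg y_K$ is prime to $p$. Hence $X$ has a closed
point of degree prime to $p$. Since $k$ is $p$-special, this point is
rational.

Finally, we consider $(E_7,3)$. The center has order $2$, so $G$ is the
twist of the split group by a class in $\HH^1(k,E_7)$. By (R1), it is
enough to show that $r$ is injective on this set. The Weyl group of $E_6$
contains a Sylow $3$-subgroup of that of $E_7$. So every class comes from
the Levi subgroup $(E_6\times\Gm)/\mu_3$, and hence from $E_6$. The map
$\HH^1(k,F_4\times\mu_3)\to\HH^1(k,E_6)$ is surjective (see
\cite[\S3]{Gar01}), and $F_4\times\mu_3\to E_7$ factors through
$F_4\times\Gm$. Therefore $\HH^1(k,F_4)\to\HH^1(k,E_7)$ is surjective. It
preserves $r$ by (R2), and $r$ is injective on $\HH^1(k,F_4)$ by (R1) and
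the case already proved. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E8}]
The scheme of isomorphisms from $G$ to $G'$ is a $G$-torsor. Its invariant
is $r(G')-r(G)$ by (R1). So (1) and the injectivity in (2) follow from
Theorem \ref{thm:main}. By Proposition \ref{prop:forms}(1), (3), the image
in (2) consists of the elements $[A]\cup(c)$ with $A$ of degree $5$. These
are the symbols, because every such $A$ is cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
(1) The variety $\mathcal O$ is the twist of $M/H$ by the class of $G$ in
$\HH^1(k,M)$. So $G(k)\backslash\mathcal O(k)$ is the fiber of
$\HH^1(k,H)\to\HH^1(k,M)$ over this class. By Theorem \ref{thm:E8}, the
fiber consists of all $\eta$ such that $r(\eta)=r(G)$. Now the statement
follows from Proposition \ref{prop:forms}(3).

(2) The cubic algebra is clearly an invariant of the orbit. Suppose that
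$x,y$ define isomorphic cubic algebras. After applying an element of
$\GL(2)$, we have $F_y=\lambda F_x$ with $\lambda\in k^{\times}$.
Evaluating at a point, we see that $\lambda$ is a quotient of two values
of $\det$. For invertible $a\in\J$, the operator $U_a$ multiplies $\det$
by $\det(a)^2$ and the scalar $\det(a)$ multiplies it by $\det(a)^3$. So
$\lambda$ is the multiplier of an element of $GE_6(k)$, and we may assume
that $F_y=F_x$.

Let $G_1$ be the group of isometries of $\det$. By \cite[Theorem 3.1]{KY}
and its proof, applied over $\ks$, the stabilizer of $x$ maps onto the
stabilizer of $F_x$ in $\GL(1)\times\GL(2)$. The kernel is a form $G_x$ of
the standard subgroup $\Spin(8)$. Hence the points with cubic form $F_x$
make up the homogeneous space $G_1/G_x$. The elements of $G_1$ which carry
$x$ to $y$ form a $G_x$-torsor, which induces the trivial $G_1$-torsor.
Its Rost invariant is $0$ by (R2). So it has a rational point by Theorem
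\ref{thm:main}.
\end{proof}

\section{The two remaining cases}
\label{sec:fail}

In this section, we prove Theorem \ref{thm:fail}. We first construct
torsors under centralizers of elements of order $3$, and then make them
visible in the whole group by a ramified twist.

Let $\kappa_0=\Q(\zeta)$, where $\zeta$ is a primitive cube root of unity.
We fix an extension $L/\kappa_0$ with Galois group $\Gamma\cong(\Z/3)^2$
whose local degrees are all at most $3$. For example, take primes
$q_1,q_2\equiv1\bmod3$, each of which is a cube modulo the other, and
adjoin the cyclic cubic fields of conductors $q_1,q_2$. Let
$\chi_1,\chi_2$ be a basis of the characters of $\Gamma$, and let
$\chi_3=-\chi_1-\chi_2$, $\chi_4=\chi_1-\chi_2$. We denote the cubic field
of $\chi_i$ by $L_i$, its group of norms by $N_i\subset\kappa_0^{\times}$,
and cyclic algebras by $(\chi_i,c)$.

\begin{lem}
\label{lem:numbers}
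\begin{itemize}
\item[(1)] There exist $c_1,c_2\in\kappa_0^{\times}$ such that
$[(\chi_1,c_1)]+[(\chi_2,c_2)]=0$ and $c_1c_2\notin N_1N_2N_3$.
\item[(2)] There exists $\lambda\in N_1\cap N_2$ such that
$\lambda\notin\kappa_0^{\times3}\,\mathrm N_{L/\kappa_0}(L^{\times})$.
\end{itemize}
\end{lem}
\begin{proof}
(1) We say that a place has type $j$ if its decomposition group is
$\Ker\chi_j$. For $c\in\kappa_0^{\times}$, let $\phi_j(c)\in\Ker\chi_j$ be
the sum of the local Artin symbols of $c$ at the places of type $j$. By
the reciprocity law, $\sum_j\phi_j(c)=0$. Any two of the four kernels are
independent. So if two of the $\phi_j(c)$ vanish, then all do. If
$c\in N_i$, its symbols at the places of types $j\neq i$ are trivial.
Hence every $\phi_j$ vanishes on $N_1N_2N_3$.

Take a Brauer class with invariant $1/3$ at one place of type $3$, $-1/3$
at one place of type $4$, and $0$ elsewhere. It is split by $L_1$ and by
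$L_2$, and so can be written as $[(\chi_1,c_1)]=-[(\chi_2,c_2)]$. Its
local invariants show that $\phi_2(c_1)=0$, $\phi_1(c_2)=0$ and
$\phi_3(c_2)\neq0$. Therefore $\phi_2(c_1c_2)=\phi_2(c_2)\neq0$.

(2) We use Scholz's method of central extensions. The class
$\chi_1\cup\chi_2$ vanishes locally, and so globally. Hence $L$ is
contained in a field $L'$ whose Galois group over $\kappa_0$ is the
non-abelian group of order $27$ and exponent $3$. Let $I_L$ be the idele
group, $\mathrm N$ the norm to $\kappa_0$ and $\psi:I_L\to\Gal(L'/L)$ the
Artin map. It is $\Gamma$-invariant because $\Gal(L'/L)$ is central. Since
the decomposition groups in $\Gamma$ are cyclic,
$\widehat{\HH}{}^{-1}(\Gamma,I_L)=0$. So $\psi=\psi'\circ\mathrm N$ for a
homomorphism $\psi'$ on $\mathrm N(I_L)$, which is trivial on
$\mathrm N(L^{\times})$.

Let $c\in\kappa_0^{\times}$. Then $c^3=\mathrm N(x)$ for an idele $x$ whose
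components are $1$ except at one place above each place of $\kappa_0$,
where they are $c$ or $c^3$. The local extensions of $L'/\kappa_0$ are
abelian of exponent dividing $3$. So each local symbol of $x$ equals that
of $c^3$ and is trivial. Hence $\psi'$ is trivial on $\kappa_0^{\times3}$.

The Weil group of $L/\kappa_0$ maps onto $\Gal(L'/\kappa_0)$. The
commutator of lifts of two generators is an idele class of $L$ with
trivial norm, on which $\psi$ is not trivial. The norm $\lambda$ of an
idele in this class lies in $\kappa_0^{\times}$, and $\psi'(\lambda)$ is
not trivial. By the Hasse norm theorem, $\lambda\in N_1\cap N_2$.
\end{proof}

Let $G$ be an exceptional group over a field $\kappa\supset\kappa_0$ and
$z\in G(\kappa)$ a non-central element of order $3$. Let $C$ be the
centralizer of its image in $G^{\ad}$. Let $K=\kappa((t))$, and let $G_t$
be the twist of $G_K$ by $(t)\in\HH^1(K,\langle z\rangle)$. Then $C_K$ is
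a subgroup of $G_t^{\ad}$.

\begin{lem}
\label{lem:twist}
Let $Y_0$ be a $C$-torsor over $\kappa$. Suppose that over every finite
extension of $\kappa$ of degree prime to $3$, the group $C^{\circ}$ is
anisotropic and $Y_0$ has no point. Then the induced $G_t^{\ad}$-torsor
has no point over any finite extension of $K$ of degree prime to $3$.
\end{lem}
\begin{proof}
Let $Y=Y_0\times^CG^{\ad}$ and $\ol Y=Y_0\times^C\ol{G^{\ad}}$. The
element $z$ acts on them by conjugation on the second factor, and its
fixed locus on $Y$ is $Y_0$. The torsor in question is the twist of $Y_K$
by $(t)$. So a point over an extension $K_1$ is a point
$y\in Y(K_1(t^{1/3}))$ on which a generator of the Galois group acts
as $z$.

Suppose that $[K_1:K]$ is prime to $3$. Then the residue field $\kappa_1$
has degree prime to $3$ over $\kappa$, and $K_1(t^{1/3})/K_1$ is totally
ramified of degree $3$. Since $\ol Y$ is projective, $y$ specializes to a
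point $y_0\in\ol Y(\kappa_1)$, which is fixed by $z$. By assumption,
$y_0\notin Y$. So $y_0$ determines a proper parabolic subgroup of
$G^{\ad}$ over $\kappa_1$ which is normalized by $z$. By Lemma
\ref{lem:parabolic}, $C^{\circ}$ is isotropic over $\kappa_1$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
(I) {\it Type $E_8$.}
Let $\kappa=\kappa_0((s_1))((s_2))$ and
$A=(\chi_1,s_1)\otimes(\chi_2,s_2)$. This is a division algebra of degree
$9$ and exponent $3$, consisting of twisted Laurent series over $L$.
Considering leading terms, we have
\begin{equation*}
\kappa_0^{\times}\cap\kappa^{\times3}\Nrd(A^{\times})
=\kappa_0^{\times3}\,\mathrm N_{L/\kappa_0}(L^{\times}).
\end{equation*}
So $\lambda$ in Lemma \ref{lem:numbers}(2) satisfies $[A]\cup(\lambda)=0$
and $\lambda\notin\kappa^{\times3}\Nrd(A^{\times})$. By taking norms, we
see that the second property persists over extensions of degree prime
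to $3$. Also $A$ remains a division algebra over them.

The split group of type $E_8$ has an element $z$ of order $3$ with
centralizer $\SL(9)/\mu_3$. Since $A$ has exponent $3$, it comes from a
cocycle in this subgroup. Twisting by it, we obtain a group $G$ with
$C=\SL_1(A)/\mu_3$. Let $Y_0$ be the $C$-torsor induced by
$\lambda\in\HH^1(\kappa,\SL_1(A))$. The image of $\HH^1(\kappa,\mu_3)$ in
$\HH^1(\kappa,\SL_1(A))$ consists of the classes of cubes. So the
assumption of Lemma \ref{lem:twist} is satisfied.

Let $X$ be the $G_t$-torsor induced by $\lambda$. Then $r(X)=0$ by (R2),
(R3). Since $G_t=\Aut(G_t)$, Lemma \ref{lem:twist} shows that $(G_t,X)$
has the required property.

\smallskip
(II) {\it Type $E_6$.}
The split group has an element $z$ of order $3$ such that
\begin{equation*}
C^{\circ}=\SL(3)^3/Z,\qquad Z=\{(a_1,a_2,a_3)\in\mu_3^3\mid a_1a_2a_3=1\}.
\end{equation*}
The group $C/C^{\circ}$ has order $3$ and permutes the factors cyclically.
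Let $\kappa=\kappa_0((s))$ and $A_i=(\chi_i,s)$ for $i=1,2,3$. These are
pairwise non-isomorphic division algebras, and they remain so over
extensions of degree prime to $3$. The sum of their classes is $0$. So
they come from a cocycle in $C^{\circ}$. Twisting by it, we obtain a group
$G$ with $C^{\circ}=(\prod\SL_1(A_i))/Z$. Its Tits class is
$\pm([A_1]-[A_2])\neq0$.

Let $c_1,c_2$ be as in Lemma \ref{lem:numbers}(1), and let $Y_0$ be the
$C$-torsor induced by
\begin{equation*}
\eta=(c_1,c_2,1)\in\HH^1\Bigl(\kappa,\prod\SL_1(A_i)\Bigr).
\end{equation*}
Suppose that $Y_0$ has a point over an extension of degree prime to $3$.
Twisting by $\eta$ does not change the algebras $A_i$. So a point outside
the $C^{\circ}$-torsor induced by $\eta$ would give isomorphisms between
different $A_i$. Hence $\eta$ is trivial in the cohomology of $C^{\circ}$
over this extension, and comes from that of $Z$. Taking norms, we obtain
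\begin{equation*}
c_1c_2\in\Nrd(A_1^{\times})\Nrd(A_2^{\times})\Nrd(A_3^{\times}).
\end{equation*}
The leading coefficients of the elements of $\Nrd(A_i^{\times})$ lie in
$N_i$. So $c_1c_2\in N_1N_2N_3$, which is a contradiction. Therefore the
assumption of Lemma \ref{lem:twist} is satisfied.

Let $X$ be the $G_t$-torsor induced by $\eta$. By (R2), (R3),
\begin{equation*}
r(X)=\pm\bigl([A_1]\cup(c_1)+[A_2]\cup(c_2)\bigr)
=\pm(s)\cup\bigl([(\chi_1,c_1)]+[(\chi_2,c_2)]\bigr)=0.
\end{equation*}
The scheme of isomorphisms from $G_t$ to its twist by $X$ has two
components. By Lemma \ref{lem:twist}, the inner component has no point of
degree prime to $3$. The two groups have the same Tits class, which has
order $3$. A point of the outer component would make this class equal to
its negative, and so its degree is divisible by $3$. This completes the
proof of Theorem \ref{thm:fail}.
\end{proof}

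\end{document}
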